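\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{The hyperbolic inverse problem for Maxwell's equations in birefringent media.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that electromagnetic measurements on an arbitrary open part of the boundary, over a finite time, determine a compact three-dimensional manifold and its anisotropic permittivity and permeability up to one diffeomorphism. We prove this in two cases in which waves travel with two different speeds. Every smooth uniaxial medium is determined among the smooth uniaxial media, and a generic smooth medium is determined among all smooth media. Nothing is assumed about the rays or the topology. The domains of influence of the BC-method are replaced by the support of the kernel of an operator that intertwines the two wave groups. We also prove a theorem of Holmgren type for smooth birefringent media.
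\end{abstract}

\section{Introduction.}

Let $M$ be a smooth compact connected oriented three-dimensional manifold with boundary. We study Maxwell's system
\begin{equation}\label{max}
\partial_tD=dH,\quad \partial_tB=-dE,\quad dD=dB=0,\quad D=\e E,\quad B=\mu H .
\end{equation}
Here $E,H$ are 1-forms, $D,B$ are 2-forms, and $\e,\mu$ are the Hodge operators of two smooth time-independent Riemannian metrics. In local coordinates $d$ is curl or div, and $\e(x),\mu(x)$ are arbitrary positive definite matrices. We call $(M,\e,\mu)$ a medium and write $u=(D,B)$.

Let $\Gamma\subset\partial M$ be open and nonempty. Given a smooth 1-form $f$ supported in $\Gamma\times(0,T_0]$, solve (\ref{max}) with $u|_{t=0}=0$ and $E_{\tan}=f$ on $\partial M\times(0,T_0)$. The admittance operator is
\begin{equation}
\Lambda f=H_{\tan}|_{\Gamma\times(0,T_0)} .
\end{equation}
It does not change when $\e$ and $\mu$ are pulled back by one and the same diffeomorphism fixing $\Gamma$.

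The matrix $Q(x,\xi)$ defined by $QD=-\xi\times\mu^{-1}(\xi\times\e^{-1}D)$ has eigenvalues $0,\lambda_1^2,\lambda_2^2$, where $\lambda_1(x,\xi)\ge\lambda_2(x,\xi)>0$ for $\xi\ne0$. The Fresnel polynomial is
\begin{equation}
p(x,\tau,\xi)=(\tau^2-\lambda_1^2)(\tau^2-\lambda_2^2).
\end{equation}
Let $a_1,a_2,a_3$ be the eigenvalues of $\e^{-1}\mu$ at $x$. If they coincide, the impedance is scalar and $\lambda_1=\lambda_2$. Otherwise the medium is birefringent at $x$. It is \emph{uniaxial} if exactly two of the $a_j$ coincide, and \emph{biaxial} if they are distinct. Denote by $\mathrm{dist}$ the distance in $M$ defined by the slow waves, that is, by the norm $|X|=\max\{\xi\cdot X:\lambda_2(x,\xi)\le1\}$. Put
\[
T_*=\sup_{x\in M}\mathrm{dist}(x,\Gamma).
\]

We call a covector a \emph{normal} to a closed set $S$ at $X\in S$ if it equals $d\phi(X)$, where $\phi$ is smooth and $\phi|_S$ has a local extremum at $X$. A medium has the \emph{property} (H) if it extends smoothly across $\partial M$ in such a way that every normal $(\tau,\xi)$ to the support of a smooth local solution of (\ref{max}) satisfies $|\tau|\ge\lambda_2(x,\xi)$. In other words, unique continuation holds across surfaces that move more slowly than both waves.

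\begin{theorem}\label{T1}
Let $(M_j,\e_j,\mu_j)$, $j=1,2$, be two media whose oriented boundaries have a common open part $\Gamma$. Assume one of the following:

{\rm(a)} Both media are uniaxial at every point.

{\rm(b)} The first medium has the property {\rm(H)} and is biaxial outside a set of zero two-dimensional Hausdorff measure. The second medium is arbitrary.

Suppose that $\Lambda_1=\Lambda_2$ on $\Gamma\times(0,T_0)$, where $T_0>2T_*$ and $T_*$ refers to the first medium. Then there is a diffeomorphism $\Phi:M_1\to M_2$, equal to the identity on $\Gamma$, such that
\[
\e_1=\Phi^*\e_2,\qquad \mu_1=\Phi^*\mu_2 .
\]
\end{theorem}

\begin{theorem}\label{T2}
On any $M$, the pairs $(\e,\mu)$ that satisfy the assumption on the first medium in {\rm(b)} form a residual set in the $C^\infty$ topology. Every medium that is real analytic in a neighborhood of $M$ has the property {\rm(H)}.
\end{theorem}

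At a biaxial point choose a frame in which $\mu=I$ and $\e^{-1}=\mathrm{diag}(a_1,a_2,a_3)$, $a_1<a_2<a_3$. The velocities of conical refraction are
\begin{equation}
v_\pm=(a_3-a_1)^{-1/2}\Big(\sqrt{a_3(a_2-a_1)},\ 0,\ \pm\sqrt{a_1(a_3-a_2)}\Big).
\end{equation}

\begin{theorem}\label{T3}
Let $(\tau,\xi)$ be a normal at $(t,x)$ to the support of a smooth local solution of (\ref{max}). If the medium is uniaxial near $x$, then $p(x,\tau,\xi)=0$. If it is biaxial at $x$, then either $p(x,\tau,\xi)=0$ or $|\tau|=|v_\pm\cdot\xi|$ for one of the signs.
\end{theorem}

In particular, every smooth uniaxial medium has the property (H). We do not know whether every smooth biaxial medium has it, and we do not treat media that change type across a surface. So uniqueness for completely arbitrary smooth media remains open.

For a scalar wave equation the analogue of Theorem \ref{T1} was obtained by the BC-method ([B], [BK], [KKL]), which rests on Tataru's theorem [T]. Eskin [E] reorganized that proof into a local step and a global step, and we keep this division. The method was carried over to Maxwell's system in [BG] and [KLS]. The theorem of Kurylev, Lassas and Somersalo [KLS] assumes scalar impedance, hence a single speed. The fixed frequency theorems of [OPS] and [KSU] also assume that $\e$ and $\mu$ are proportional. For general smooth tensors we know only of results on the boundary [HT]. The recently announced solution [O] of the anisotropic Calder\'on problem concerns one metric. Applied to electrostatics and magnetostatics it could give only two unrelated diffeomorphisms, and we do not use it.

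The difficulty is well known. The BC-method identifies the waves produced in a given time with all fields in a domain of influence. With two speeds one only has inclusions between these waves and the fields in the slow and the fast domains (see [BBI], [BL]).

We work instead with an operator $U$ that takes waves in one medium to waves in the other, as in the Gelfand--Levitan theory. Its kernel solves Maxwell's system in each of its two variables, so Theorem \ref{T3} restricts the shape of its support. We first show that the support is tangent to the diagonal at the boundary of the region already recovered. We then show that if its relative width is $\kappa$, the two media differ by $o(\kappa)$. This lets us shrink the support to the diagonal. The second step uses the algebraic link between the two sheets of the Fresnel surface. Such a link was used in [HILV] to recover elastic tensors from a part of the slowness surface.

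The local step is carried out in \S2, except for one estimate, which is proved in \S3. Theorems \ref{T2} and \ref{T3} are proved in \S4, and the global step is in \S5.

\section{The local step.}

We begin with some classical facts of crystal optics ([BW, Ch.~XV], [Hu, Ch.~X]). In a frame where $\mu=I$ and $\e^{-1}$ is diagonal,
\[
p=\tau^4-\tau^2\sum(a_j+a_k)\xi_i^2+|\xi|^2q,\qquad q=\sum a_ja_k\xi_i^2 ,
\]
where the sums are cyclic. The function $\lambda_1$ is convex in $\xi$, and by the energy inequality it bounds the speed of propagation. In a birefringent medium $\lambda_1=\lambda_2$ only on one or two lines, the optic axes. Off these lines $\lambda_1,\lambda_2$ are analytic algebraic functions.

In the biaxial case the optic axes are given by $\xi_2=0$, $(a_3-a_2)\xi_1^2=(a_2-a_1)\xi_3^2$. The complex projective surface $p=0$ has 16 singular points, and the real ones correspond to the optic axes. Its dual surface is obtained by replacing $a_j$ by $1/a_j$. Hence the real singular points of the dual surface are $(1,\pm v_+)$ and $(1,\pm v_-)$.

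Put $\lambda_3=|v_+\cdot\xi|$, $\lambda_4=|v_-\cdot\xi|$ in the biaxial case, and $\lambda_3=\lambda_4=0$ in the uniaxial case. Then
\begin{equation}\label{slow}
\max(\lambda_3,\lambda_4)\le\lambda_2,\ \text{ strictly on the optic axes and on a dense set.}
\end{equation}
Indeed, expanding both sides gives
\[
4a_1a_3p=\big(q+a_1a_3|\xi|^2-(a_1+a_3)\tau^2\big)^2-(a_3-a_1)^2(\tau^2-\lambda_3^2)(\tau^2-\lambda_4^2),
\]
so $p\ge0$ for $\tau=\lambda_3,\lambda_4$, with equality only on quadric cones. Moreover $|v_\pm|^2=a_2$, $\lambda_2^2\le a_2|\xi|^2\le\lambda_1^2$, and $v_\pm$ are not on the optic axes.

Now take two media. Let $A_j(D,B)=(d\mu_j^{-1}B,-d\e_j^{-1}D)$, with the boundary condition $E_{\tan}=0$. This operator is skew-adjoint in the energy norm. Put $\HH_j=(\ker A_j)^\perp$. We call an element of $\HH_j$ \emph{regular} if it is in the domain of every power of $A_j$. Regular elements are closed and smooth up to the boundary. If $\alpha$ is a pair of smooth 1-forms with compact support in the interior, then $d\alpha$ is regular.

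In \S5 we shall construct, after enlarging the manifolds slightly, an operator $U:\HH_2\to\HH_1$ such that
\begin{equation}\label{U}
UU^*=I,\qquad Ue^{tA_2}=e^{tA_1}U,\qquad UR=RU,
\end{equation}
where $R(D,B)=(D,-B)$. In this section we assume that $U$ is given.

Let $W$ be the set of interior points of $M_1$ near which
\begin{equation}\label{match}
Uv=\Phi^*v\quad\text{for all }v\in\HH_2,
\end{equation}
for some local diffeomorphism $\Phi$ into the interior of $M_2$. Since (\ref{match}) determines $\Phi$, this map is defined on all of $W$. Note that for a $3\times3$ matrix $G$,
\begin{equation}\label{zero}
\xi\times GD=0\ \text{ whenever }\ \xi\cdot D=0\quad\Longrightarrow\quad G=0 .
\end{equation}
Therefore $A_1U=UA_2$ gives $\e_1=\Phi^*\e_2$ and $\mu_1=\Phi^*\mu_2$ in $W$. Since $\|U\|\le1$, it follows that $\Phi$ is injective, and that $Ud\alpha=0$ outside $W$ when $\supp\alpha\subset\Phi(W)$.

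\begin{lemma}\label{local}
Let the first medium have the property {\rm(H)}. Let $\Omega\subset W$ be a small ball, and let $z\in\partial\Omega$ be an interior point of $M_1$. Suppose that $\Phi|_\Omega$ extends near $z$ to a diffeomorphism taking $z$ to an interior point $z'$ of $M_2$. Suppose that either the first medium is biaxial at $z$, or both media are uniaxial. Then $z\in W$.
\end{lemma}

In the first case the second medium is biaxial near $z'$, by continuity. We need the following global form of (H) (cf. [ET]).

\begin{lemma}\label{cont}
Assume {\rm(H)}, and let $O'\subset O$ be open. A smooth solution in $O\times(-T,T)$ that vanishes in $O'\times(-T,T)$ also vanishes where $|t|+\mathrm{dist}_O(x,O')<T$.
\end{lemma}

{\bf Proof:} For $\eta>0$ let $\phi(x)$ be the smaller of $T$ and $\inf\{(t^2+\eta^2)^{1/2}:(t,x)\in\supp u\}$. This function is lower semicontinuous. If $g$ is smooth and $\phi-g$ has a local minimum, then $\lambda_2(x,dg)\le1$ there, by (H). The mean value inequality for lower semicontinuous functions [CLSW] shows that $\phi$ is 1-Lipschitz for $\mathrm{dist}_O$. Since $\phi=T$ in $O'$, it remains to let $\eta\to0$. \qed

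\medskip
We start the proof of Lemma \ref{local}. Take coordinates $y$ near $z$ and $x$ near $z'$ in which $z=z'=0$ and $\Phi$ is the identity on $\Omega$. Let $\rho$ be the signed Euclidean distance to $\partial\Omega$, negative in $\Omega$. Put $\rho_+=\max(\rho,0)$ and $n=\nabla\rho(0)$.

Let $y$ and $s>\rho_+(y)$ be small. There is a constant $C$ such that for regular $v$
\begin{equation}\label{apriori}
v=0\ \text{ for }|x-y|<Cs\quad\Longrightarrow\quad e^{tA_1}Uv=0\ \text{ for }|t|<s,\ |y'-y|<s .
\end{equation}
Indeed, $e^{tA_2}v$ vanishes in a cylinder $|t|,|x-y|<C_1s$, where $C_1$ is large if $C$ is. By (\ref{match}), $e^{tA_1}Uv$ vanishes in the part of this cylinder over $\Omega$, and we apply Lemma \ref{cont}.

By (\ref{apriori}) we may apply $U$ to a pair $v$ of closed forms given only near $0$: write $v=d\alpha$ and cut off $\alpha$. The result is well defined in a smaller neighborhood, where $dUv=0$ and $A_1Uv=UA_2v$.

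We use this to fix the coordinates (cf. [LLS]). Choose $x^1,x^2,x^3$ with $d\e_2dx^j=0$. Then $(\e_2dx^j,0)$ is a static solution. So is its image under $U$, and the image has no magnetic part because $UR=RU$. Hence
\begin{equation}\label{harm}
U(\e_2dx^j,0)=(\e_1dy^j,0)
\end{equation}
for functions $y^j$ equal to $x^j\circ\Phi$ in $\Omega$. They are coordinates near $z$. From now on we use these coordinates, and (\ref{apriori}) holds in them too. We write $\lambda_k^{(j)}$ for the speeds of the two media, and $\lambda_k(\xi)$ for their common value at $0$.

Let $S$ be the support of the Schwartz kernel $K(t,x,y)$ of the map $\alpha\mapsto e^{tA_1}Ud\alpha$. We consider only small $t$ and $y$. Since $UR=RU$, the set $S$ is symmetric in $t$. By (\ref{apriori}),
\begin{equation}\label{S1}
|x-y|\le C(|t|+\rho_+(y))\quad\text{on }S .
\end{equation}
If $x\in\Omega$ or $y\in\Omega$, then $K$ is the kernel of $e^{tA_1}d$ or of $e^{tA_2}d$. So at such points of $S$, for every $\nu\in\R^3$,
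\begin{equation}\label{S2}
(x-y)\cdot\nu\le|t|\,(\lambda_1(\nu)+o(1))\quad\text{as }(t,y)\to0 .
\end{equation}
Finally, every normal $(\tau,\xi,\eta)$ to $S$ satisfies
\begin{equation}\label{S3}
|\tau|=\lambda_j^{(2)}(x,\xi)=\lambda_k^{(1)}(y,\eta)\quad\text{for some }j\le4,\ k\le2 .
\end{equation}
To see this, let $\phi|_S$ have a strict local maximum at $(t_0,x_0,y_0)$. Pair $K$ in $y$ with test forms supported ever closer to $y_0$. We obtain smooth solutions in the second medium, up to a reversal of time. We can choose the test forms so that the supports of these solutions approach $(t_0,x_0)$. Then $\phi(\cdot,\cdot,y_0)$ has local maxima on these supports at points tending to $(t_0,x_0)$, and Theorem \ref{T3} gives the first equality. The second is obtained in the same way, with $k\le2$ because of (H) and (\ref{slow}).

Put $Z=\{(x,y):(0,x,y)\in S\}$. The case $j\ne k$ of (\ref{S3}) corresponds to conversion of one type of wave into another. The next lemma excludes it.

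\begin{lemma}\label{tang}
On $Z$ we have $|x-y|=o(\rho_+(y))$ as $y\to0$.
\end{lemma}

{\bf Proof:} Let $S^*$ be the closed cone of all limits
\[
(t,w,r)=\lim r_m^{-1}\big(t_m,\,x_m-y_m,\,\rho(y_m)\big),
\]
where $(t_m,x_m,y_m)\in S$, $y_m\to0$ and $r_m\to0$. By (\ref{S1}) it suffices to prove that $(0,w,1)\in S^*$ implies $w=0$. By (\ref{S2}),
\begin{equation}\label{S2*}
(t,w,1)\in S^*,\ \ w\cdot n<-1\quad\Longrightarrow\quad w\cdot\nu\le|t|\lambda_1(\nu)\ \text{ for all }\nu .
\end{equation}
If $(\tau,\xi,\theta)$ is a normal to $S^*$, then
\begin{equation}\label{S3*}
|\tau|=\lambda_j(\xi)=\lambda_k(\xi-\theta n),\qquad j\le4,\ k\le2 .
\end{equation}
Indeed, let $\phi|_{S^*}$ have a strict local maximum at the limit above. Then
\[
\phi\big(r_m^{-1}(t,x-y,\rho(y))\big)-r_m^{-2}|y-y_m|^2
\]
has a local maximum on $S$ within $o(r_m)$ of $(t_m,x_m,y_m)$. We pass to the limit in (\ref{S3}).

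Define
\[
F(t,\nu)=\max\Big(|t|\lambda_1(\nu),\ \max\{w\cdot\nu:(t,w,1)\in S^*\}\Big).
\]
This function is finite, convex in $\nu$, and even and upper semicontinuous in $t$. Fix $\nu\ne0$, and let a smooth $g(t)$ touch $F(\cdot,\nu)$ from above at $t_1$, with tangent line $\tau t+\theta$. Then
\begin{equation}\label{lines}
|\tau|=\lambda_j(\nu)=\lambda_k(\nu+\theta n),\qquad j\le4,\ k\le2 .
\end{equation}
This is clear if $F(t_1,\nu)=|t_1|\lambda_1(\nu)$, since then $\theta=0$. Otherwise apply (\ref{S3*}) to the function $w\cdot\nu-rg(t/r)$.

Thus $F(t,\nu)-\tau t$ has a local maximum for only finitely many $\tau$. This forces $F$ to be convex in $t$. A convex function can be touched from above almost everywhere. So $F$ is piecewise linear in $t$, and each piece satisfies (\ref{lines}). The last piece has the form $t\lambda_1(\nu)+F_\infty(\nu)$. Writing $F_0(\nu)=F(0,\nu)$, we have
\[
0\le F_\infty\le F_0,\qquad F(t,\nu)\le F_0(\nu)+|t|\lambda_1(\nu).
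\]
The last piece begins no later than $t=F_0/(\lambda_1-\lambda_2)$. Hence $F_\infty$ is continuous off the optic axes.

Take $\nu_0\perp n$, $\nu_0\ne0$, such that the line $\nu=\nu_0+an$ misses the optic axes. We regard all functions on this line as functions of $a$.

We claim that $F_\infty=0$ on the line. Let $a_*$ be the minimum point of the convex analytic function $\lambda_1$. Suppose that $a<a_*$ and $F_\infty(a)>0$. For large $t$ there is a point $(t,w,1)\in S^*$ with $w\cdot\nu(a)>t\lambda_1(a)$. Also $w\cdot\nu(a_*)\le t\lambda_1(a_*)+F_0(a_*)$. Subtracting, we see that $w\cdot n\to-\infty$ as $t\to\infty$, which contradicts (\ref{S2*}). So $F_\infty=0$ for $a\le a_*$. For $a\ge a_*$ use the relation $\lambda_1(a)=\lambda_k(a+F_\infty(a))$. Near a zero of $F_\infty$ it forces $k=1$, and then $F_\infty(a)=0$ because $\lambda_1$ is strictly increasing. The claim follows by connectedness.

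By (\ref{S2*}), every $(0,w,1)\in S^*$ has $w\cdot n\ge-1$. Hence $b(a)=a+F_0(a)$ is nondecreasing. If $b(a)>a$, then the first piece of $F$ on $t\ge0$ is not the last one. So (\ref{lines}) gives
\begin{equation}\label{ab}
\lambda_2(b)\le\lambda_k(b)=\lambda_j(a)\le\lambda_2(a)\quad\text{for some }j\ge2,\ k\le2 .
\end{equation}
For large $a$ the algebraic function $\lambda_2$ is strictly increasing, so $F_0(a)=0$ there.

It follows that the closed convex cone $\{F_0=0\}$ is the epigraph of a convex homogeneous function $a_0(\nu_0)<\infty$ on $n^\perp$. We must show that this cone is $\R^3$. If it is not, then $a_0$ is finite and continuous. Put $\gamma(\nu_0)=\nu_0+a_0(\nu_0)n$.

On a line as above, let $a$ be slightly less than $a_0$. Then $a<b(a)\le a_0$. By (\ref{ab}) and analyticity, $\lambda_2$ is strictly decreasing just to the left of $a_0$, and in (\ref{ab}) we must have $k=2$ and $j\ge3$. Letting $a\to a_0$ we get
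\[
\lambda_2(\gamma)=\max(\lambda_3,\lambda_4)(\gamma),\qquad n\cdot\nabla\lambda_2(\gamma)\le0 .
\]
The equality is impossible in the uniaxial case. In the biaxial case it holds for all $\nu_0\ne0$ by continuity. By (\ref{slow}), $\gamma$ is never on an optic axis, and $\nabla\lambda_2(\gamma)$ is one of the vectors $\pm v_+,\pm v_-$. So $\nabla\lambda_2(\gamma)$ is a constant vector $v$, with $v\cdot\gamma>0$ and $v\cdot n\le0$. But $\gamma(\nu_0)+\gamma(-\nu_0)$ is a nonnegative multiple of $n$. This is a contradiction. \qed

\medskip
Put $\psi(y)=\rho(y)+|y|^2$. The following lemma will be proved in \S3.

\begin{lemma}\label{coef}
Let $|y_0|,\ell,\kappa$ be small. Suppose that $|x-y|\le\kappa\ell$ whenever $(x,y)\in Z$ and $\psi(y)\le\psi(y_0)+4\ell$. Then
\begin{equation}\label{est}
|\e_1-\e_2|(y_0)+|\mu_1-\mu_2|(y_0)\le C(\kappa\ell+\kappa^{3/2}),
\end{equation}
where $C$ does not depend on $y_0,\ell,\kappa$. If the assumption holds for every $\kappa>0$, then $y_0\in W$.
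\end{lemma}

We can now finish the proof of Lemma \ref{local}. Choose a basis $\nu_1,\nu_2,\nu_3$ such that at each $\nu_l$
\begin{equation}\label{good}
\lambda_1>\lambda_2>\max(\lambda_3,\lambda_4),\qquad n\cdot\nabla\lambda_1\ne0,\qquad n\cdot\nabla\lambda_2\ne0 .
\end{equation}
These conditions hold on an open dense set. Put $\|w\|=\max_l|w\cdot\nu_l|$, and fix a small $\sigma>0$. On $Z$ we have $x=y$ where $\rho(y)\le0$, and $|y|^2\le\psi(y)$ elsewhere. So by Lemma \ref{tang}, for all small $r$,
\begin{equation}\label{start}
\|x-y\|\le\tfrac\sigma2\max(\psi(y),0)\quad\text{on }Z\cap\{\psi(y)\le4r\}.
\end{equation}
For $0<\delta<r$ let
\[
g(a)=\tfrac\sigma2\big(a+\sqrt{a^2+\delta^2}\big).
\]
Then $g(a)>\sigma\max(a,0)$, $0<g'<\sigma$ and $g/g'=\sqrt{a^2+\delta^2}$. We claim that for $0\le s\le r$
\begin{equation}\label{barrier}
\|x-y\|<g(\psi(y)-s)\quad\text{on }Z\cap\{\psi(y)\le4r\}.
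\end{equation}

This holds for $s=0$ by (\ref{start}). If it fails, there is a first $s$ for which equality occurs, say at $(x_0,y_0)$. By (\ref{start}), $\rho(y_0)>0$ and $0<\psi(y_0)<2r$. Put $\kappa=g'(\psi(y_0)-s)$, and define $\ell$ by $g(\psi(y_0)-s)=8\kappa\ell$. Then $8\ell<3r$, and $g$ grows by at most a factor $e$ when its argument increases by $4\ell$. Hence Lemma \ref{coef} applies with a fixed multiple of $\kappa$, and (\ref{est}) holds.

For some $\nu=\pm\nu_l$ the function $(x-y)\cdot\nu-g(\psi(y)-s)$ has a local maximum on $Z$ at $(x_0,y_0)$. Subtract $|x-x_0|^2+|y-y_0|^2+mt^2$, maximize over $S$, and let $m\to\infty$. Then (\ref{S3}) gives
\[
\lambda_j^{(2)}(x_0,\nu)=\lambda_k^{(1)}\big(y_0,\nu+\kappa\nabla\psi(y_0)\big),\qquad k\le2 .
\]
Since $\sigma$ and $r$ are small, (\ref{good}) forces $j=k$. Using (\ref{good}) again, and then (\ref{est}), we obtain
\[
c\kappa\le|\lambda_k^{(2)}(x_0,\nu)-\lambda_k^{(1)}(y_0,\nu)|\le C(\kappa\ell+\kappa^{3/2})\le C'\kappa(r+\sigma^{1/2}).
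\]
The constants do not depend on $\sigma,r,\delta$. So this is false for small $\sigma$ and $r$, and (\ref{barrier}) is proved.

Take $s=r$ and let $\delta\to0$. We get $x=y$ on $Z\cap\{\psi(y)<r\}$. The last assertion of Lemma \ref{coef}, with $y_0=0$ and $\ell=r/8$, gives $z\in W$. \qed

\section{The conclusion of the proof of Lemma \ref{local}.}

It remains to prove Lemma \ref{coef}. We identify closed 2-forms with divergence free vector fields. The following algebraic fact explains why the two types of waves cannot be moved by different diffeomorphisms.

\begin{lemma}\label{comm}
Let $\e,\mu$ be constant and birefringent. Let $P$ be a real linear map from trace free matrices to vectors, and put $P(\xi)D=P(D\otimes\xi)$ for $D\cdot\xi=0$. Suppose that $P(\xi)$ maps $\xi^\perp$ to itself and commutes there with $Q(\xi)$, for all $\xi$. Then $P(\xi)=(X\cdot\xi)I$ for some vector $X$.
\end{lemma}

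{\bf Proof:} The assumptions are polynomial identities, so they also hold for complex $\xi$.

In the biaxial case, the kernel of $\tau^2-Q(\xi)$ in $\xi^\perp$ is a line at each smooth point of the cone $\{p=0\}\subset\C^4$. The map $P(\xi)$ acts on this line by a number $m(\tau,\xi)$. The function $m$ is holomorphic, homogeneous of degree one, and even in $\tau$. The cone is a hypersurface whose singular set has codimension two in it, so it is normal. Therefore $m$ is the restriction of a function holomorphic near $0$, and by homogeneity of a linear form. Being even in $\tau$, it equals $X\cdot\xi$.

In the uniaxial case let $a_1=a_2$. The eigenvectors of $Q$ in $\xi^\perp$ are $(\xi_2,-\xi_1,0)$ and $(\xi_1\xi_3,\xi_2\xi_3,-\xi_1^2-\xi_2^2)$. They are eigenvectors of $P(\xi)$. Each has coprime components, so the two eigenvalues of $P(\xi)$ are linear forms. The two vectors are parallel on both planes $\xi_2=\pm i\xi_1$. So the two forms coincide. \qed

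\medskip
{\bf Proof of Lemma \ref{coef}:} Rescale the ball $|y-y_0|<\ell$ to the unit ball. The coefficients stay bounded in $C^\infty$, and their gradients are $O(\ell)$. Below $v$ runs through a bounded set of smooth closed pairs. We write $f=O_\gamma$ if
\[
\|f\|_{C^k(|y|\le1/2)}\le C_{k,\eta}\,\kappa^{\gamma-\eta}\quad\text{for all }k\text{ and all }\eta>0 .
\]
By interpolation, this holds as soon as $f$ is bounded in $C^\infty$ and satisfies such bounds in $L^2$.

Let $\omega$ be a ball of radius $\kappa$ in the unit ball, and let $4\omega$ be the concentric ball of radius $4\kappa$. Write $v=d\alpha$ in $4\omega$ with $|\alpha|\le C\kappa\sup_{4\omega}|v|$, and cut off $\alpha$ outside $3\omega$. By the assumption on $Z$ this does not change $Uv$ in $\omega$. Since $\|U\|\le1$,
\begin{equation}\label{L2}
\|Uv\|_{L^2(\omega)}\le C|\omega|^{1/2}\sup_{4\omega}|v| .
\end{equation}
Also $dUv=0$ and $A_1^kUv=UA_2^kv$. By elliptic regularity $Uv$ is bounded in $C^\infty(|y|\le1/2)$.

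For closed affine $v$ we can write $Uv=P_0(y)v+P(y)\nabla v$, where the coefficients are bounded in $C^\infty$. They act separately on $D$ and $B$. By (\ref{L2}), the $L^2(\omega)$ norms of $P_0$ and $P$ are at most $C|\omega|^{1/2}$ and $C\kappa|\omega|^{1/2}$. Subtracting from a general $v$ its Taylor polynomial of degree one on each $\omega$, we get
\begin{equation}\label{exp}
Uv=P_0v+P\nabla v+O_2,\qquad \|P\|_{L^2}\le C\kappa,\qquad P=O_1 .
\end{equation}

Let $\LL_X$ denote the Lie derivative. We claim that for any matrix function $G$ and vector field $X$,
\begin{equation}\label{flux}
Uv=Gv+\LL_Xv+O_\gamma\ \text{ for all }v\quad\Longrightarrow\quad G=I+O_\gamma .
\end{equation}
We may treat $D$ and $B$ separately. Both $Uv$ and $\LL_Xv$ are closed, so $\operatorname{div}Gv=O_\gamma$. Taking linear and then constant $v$, we find $G=mI+O_\gamma$ with a constant $m$.

To find $m$, take $v=\chi n$, where $\chi\ge0$ is a fixed function, constant in the direction $n$ and supported within distance $1/4$ of the line $\R n$. Follow the cylinder of radius $1/2$ around this line in the direction $-n$ until its cross section lies in $\Omega$. On this piece of the cylinder $\psi\le\psi(y_0)+4\ell$, so $Uv=0$ on its lateral surface. At the far end $Uv=v$. Hence $Uv$ and $v$ have the same flux through the cross section at the center of the ball. The flux of $\LL_Xv=\operatorname{curl}(v\times X)$ is zero. So $m=1+O_\gamma$, and (\ref{flux}) follows.

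By (\ref{exp}) and (\ref{flux}) with $X=0$, we have $Uv=v+O_1$. If $\kappa$ can be taken arbitrarily small, then $Uv=v$ near $y_0$. By (\ref{apriori}) and the density of regular elements this gives $y_0\in W$.

In general, $A_1U=UA_2$ and (\ref{zero}) now give $\e_1-\e_2=O_1$ and $\mu_1-\mu_2=O_1$. Apply the identities $dU=0$ and $A_1U=UA_2$ to $v=(\xi\cdot(y-y_1))^2v_0$, where both components of $v_0$ are orthogonal to $\xi$, and evaluate at $y_1$. We find that, up to errors $O_2$, the map $P(y_1,\xi)$ preserves $\xi^\perp\oplus\xi^\perp$ and commutes there with the symbol of $A_2$.

These are linear conditions on $P(y_1)$, and they depend continuously on the medium. When they hold exactly, the electric block of $P$ satisfies the assumptions of Lemma \ref{comm} and determines the magnetic block. So the exact solutions form the fixed space of maps $P\nabla=X\cdot\nabla$. Projecting onto this space, we obtain a vector field $X=O_1$ with
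\[
\|X\|_{L^2}\le C\kappa,\qquad P\nabla v=X\cdot\nabla v+O_2 .
\]
The operator $\LL_X-X\cdot\nabla$ has order zero. So (\ref{flux}) gives
\[
Uv=v+\LL_Xv+O_2 .
\]

Insert this into $A_1U=UA_2$. Since $\LL_X$ commutes with $d$, (\ref{zero}) yields
\begin{equation}\label{lie}
\e_1^{-1}=\e_2^{-1}+\LL_X(\e_2^{-1})+O_2,\qquad \mu_1^{-1}=\mu_2^{-1}+\LL_X(\mu_2^{-1})+O_2 .
\end{equation}
Hence $U$ takes an electric field $E$ to $E+\LL_XE+O_2$. By (\ref{harm}) it fixes $E=dx^j$, so $\nabla X=O_2$. Together with the $L^2$ bound this gives $|X|\le C\kappa$. Thus the Lie derivatives in (\ref{lie}) are at most $C\kappa\ell+O_2$, and (\ref{est}) follows. \qed

\section{Unique continuation.}

Theorem \ref{T3} belongs to the theory of [T], [RZ], [H2]; for isotropic media see [EINT]. That theory works at zero real time frequency. We shall choose a ray of complex frequencies that avoids the double roots of $p$, and replace the Carleman estimate by a subharmonicity argument. For products of two operators compare [H1].

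We have
\[
pI=(\tau^2+Q-\operatorname{tr}Q)(\tau^2-Q)+\operatorname{adj}Q,
\]
and $(\operatorname{adj}Q)D$ is a polynomial vector times $\xi\cdot D$. The same applies to $B$. So every solution of (\ref{max}) satisfies
\begin{equation}\label{scal}
p(x,-i\partial_t,-i\partial_x)u=R_3u,
\end{equation}
where $R_3$ is a time-independent matrix operator of order three.

Let $h$ be a small parameter. In the biaxial case put $\tilde u=u$. In the uniaxial case $p=q_1q_2$, where $q_1,q_2$ are Lorentzian quadratic forms with smooth coefficients, and we put
\[
\tilde u=\big(u,\ h\nabla_xu,\ h^{3/2}q_1(x,-i\partial)u\big).
\]
In both cases $\tilde u$ satisfies a system
\begin{equation}\label{sys}
\big(\operatorname{diag}p_j(x,-ih\partial)+h^{1/2}R_h(x,-ih\partial)\big)\tilde u=0 .
\end{equation}
Here all $p_j$ equal $p$ and $m=4$, or each $p_j$ is $q_1$ or $q_2$ and $m=2$. The differential operator $R_h$ has order at most $m$ in $x$, and its coefficients are time-independent and bounded in $C^\infty$.

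Suppose that $N=(\tau_0,\nu)$ is a normal to $\supp u$ at the origin that violates the conclusion of Theorem \ref{T3}.

\begin{lemma}\label{ray}
There is $z_0$ with $\im z_0>0$ that is not a multiple root of any of the polynomials $z\mapsto p_j\big(0,(0,\xi)-zN\big)$, $\xi\in\R^3$.
\end{lemma}

{\bf Proof:} In the uniaxial case these are real polynomials of degree two, so any $z_0$ will do.

Consider the biaxial case. If $\tau_0=0$, the polynomial is $(\zeta\cdot\zeta)\,q(\zeta)$ with $\zeta=\xi-z\nu$. A nonreal multiple root is a root of both factors. Since
\[
q(\zeta)-a_1a_3\,\zeta\cdot\zeta=(a_3-a_1)(v_+\cdot\zeta)(v_-\cdot\zeta),
\]
it would give $v_+\cdot\nu=0$ or $v_-\cdot\nu=0$, which is excluded.

Let $\tau_0\ne0$. For $\xi=0$ the only root is $0$. By homogeneity it suffices to show that only finitely many unit vec$\xi$ give a nonreal multiple root, since we can then choose $\arg z_0$ outside a finite set. These vectors form a semialgebraic set. If it is infinite, there is a smooth arc $\zeta(s)=(0,\xi(s))-z(s)N$ with $|\xi|=1$, $\xi'\ne0$, $z\notin\R$, on which $p=N\cdot\nabla p=0$. By Euler's identity and by differentiation in $s$, $\nabla p(\zeta)$ also annihilates $(0,\xi)$ and $(0,\xi')$. Choose $s$ so that $\zeta$ is not a singular point. Then the tangent plane to $p=0$ at the nonreal point $\zeta$ is real and contains $N$. This plane is a singular point of the dual surface, for otherwise it would determine $\zeta$, and $\zeta$ would be real. Hence $|\tau_0|=|v_\pm\cdot\nu|$, which is excluded. \qed

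\medskip
Let $\psi(x)$ be a smooth real function with $\psi(0)=0$, $\nabla\psi(0)=\nu$. Let $a=a_h$ be a bounded operator on an auxiliary Hilbert space $\mathcal K$. Denote by $P(z)$ the operator obtained from (\ref{sys}) by the substitution
\[
-ih\partial_t\to a-z\tau_0,\qquad -ih\partial_x\to-ih\partial_x-z\nabla\psi .
\]
It acts on functions of $x$ with components in $\mathcal K$. We write $\|\cdot\|_k$ for the semiclassical Sobolev norms, and a prime for $\partial/\partial z$.

\begin{lemma}\label{sub}
For all small $r>0$ and every $\beta>0$ there is $\eta_0>0$ with the following property. Assume that $\|a\|\le r$ and $\|[a,a^*]\|\le\beta h$. Let $v_h(z)$ be holomorphic for $|z-z_0|<2r$, smooth in $x$, and supported in $|x|\le r$. Suppose that for some $\eta_1>0$
\[
\|v_h(z)\|\le Ce^{\eta_0/h},\qquad \|P(z)v_h(z)\|_m\le Ce^{-\eta_1/h}.
\]
Then $\|v_h(z_0)\|\le e^{-\eta_2/h}$ for small $h$, where $\eta_2=\min(\eta_0,\eta_1/2)$.
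\end{lemma}

{\bf Proof:} The symbols $p_j$ are elliptic for large $\xi$. Freezing the coefficients and using Lemma \ref{ray}, we have for small $r$ and $h$
\[
\|v\|\le C(\|Pv\|+\|P'v\|),\qquad \|v\|_{2m}\le C(\|Pv\|_m+\|v\|).
\]
Up to $O(h^{1/2})$ the operator $P$ is diagonal, and $[a,a^*]=O(h)$. So
\[
\|[P,P']v\|\le Ch^{1/2}\|v\|_{2m},\qquad \|P^*g\|\le\|Pg\|+Ch^{1/2}\|g\|_m .
\]

Put $c=(v',v)/\|v\|^2=\partial_z\log\|v\|^2$. Consider a point with $|z-z_0|\le r$ at which
\begin{equation}\label{pt}
\|v\|\ge e^{-\eta_2/h},\qquad |c|\le1/h .
\end{equation}
There $Pv$ and, by Cauchy's inequality, $(Pv)'$ are exponentially small compared with $\|v\|$. Put $g=P'v$ and $w=v'-cv$. The inequalities above give
\[
\|v\|\le C\|g\|,\qquad \|g\|_m\le C\|v\|,\qquad \|P^*g\|\le Ch^{1/2}\|v\| .
\]
Also $g+Pw=(Pv)'-cPv$ has norm at most $h\|v\|$. Taking the inner product with $g$, we obtain
\[
\|v\|^2\le Ch\|v\|^2+Ch^{1/2}\|w\|\|v\| .
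\]
Therefore
\begin{equation}\label{curv}
\partial_z\partial_{\bar z}\,h\log\|v\|^2=h\|w\|^2/\|v\|^2\ge c_0,
\end{equation}
where $c_0\in(0,1)$ depends only on the operator and on $\beta$.

Take $\eta_0=c_0r^2/10$. If $\|v(z_0)\|>e^{-\eta_2/h}$, then for small $h$ the function $h\log\|v\|^2-\frac12c_0|z-z_0|^2$ attains its maximum over $|z-z_0|\le r$ at an interior point. At that point (\ref{pt}) holds, and (\ref{curv}) is a contradiction. \qed

\medskip
{\bf Proof of Theorem \ref{T3}:} Changing the sign of $N$ if necessary, we may assume that it comes from a local minimum.

First let $\tau_0\ne0$. We can choose $\psi$ so that $\phi=\tau_0t+\psi(x)\ge|x|^2$ on $\supp u$ near the origin. Let $\chi=1$ on $(-\infty,\delta]$ and $\chi=0$ on $[2\delta,\infty)$, with $\delta$ small. Apply Lemma \ref{sub} with $a=0$ to
\[
v_h(z,x)=\int e^{iz\phi/h}\chi(\phi)\,\tilde u\,dt .
\]
The error $Pv_h$ comes from the region $\phi\ge\delta$, so it is exponentially small.

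We conclude that the Fourier--Laplace transform $f(\omega)$ of $\chi u$ in the variable $\phi$ decays exponentially along the ray through $z_0$. Hence, for some $\delta_1>0$, the function $e^{-i\delta_1\omega}f(\omega)$ is bounded on this ray and on the real axis. By the Phragm\'en--Lindel\"of theorem it is bounded in the upper half plane. By the Paley--Wiener theorem $\chi u=0$ for $\phi<\delta_1$. This contradicts $0\in\supp u$.

Now let $\tau_0=0$. Choose $\psi$ and $K$ so that $\psi+Kt^2\ge|x|^2+t^2$ on $\supp u$ in a small closed neighborhood of the origin. For small $t_1$, let $m(t_1)$ be the minimum of $\psi+K(t-t_1)^2$ over this part of the support. It is attained near the origin, and by the case already proved it is attained at $t=t_1$. Hence $m(t_2)\le m(t_1)+K(t_1-t_2)^2$, so $m$ is constant and equal to $0$. Adding $|x|^2$ to $\psi$, we may therefore assume that
\[
\psi(x)\ge|x|^2\quad\text{on }\supp u\cap\{|t|\le3\delta,\ |x|\le r\}.
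\]

Let $\chi$ be supported in this cylinder and equal to $1$ for $|t|\le2\delta$, $|x|\le r/2$. Let $1/h$ be an even integer, let $c>0$ be small, and put $G(t)=(\sin ct/ct)^{1/h}$. The $j$th derivative of $\sin ct/ct$ is bounded by $c^j$. So Leibniz's rule gives $|(h\partial_t)^kG|\le c^k$ everywhere, and
\[
|(h\partial_t)^kG|\le(2c)^ke^{-c^2\delta^2/6h}\quad\text{for }\delta\le|t|\le4\delta .
\]

Take $\mathcal K=\ell^2$, $\beta=48/\delta^2$ and $L=r^2/\beta h$. Define
\[
\alpha_k^2=\frac{r^2k}{k+L},\qquad (av)_k=\alpha_{k+1}v_{k+1},\quad k\ge0 .
\]
Then $\|a\|\le r$ and $\|[a,a^*]\|\le\beta h$. For $|t_0|\le\delta$ let $v_h(z)$ have the components
\[
v_k=e^{iz\psi/h}(\alpha_1\cdots\alpha_k)^{-1}(-ih\partial_t)^k(G*\chi\tilde u)(t_0,x),
\]
where the convolution is in $t$. On this sequence $a$ acts as $-ih\partial_t$. We have
\[
\sum_k\frac{(2c)^{2k}}{(\alpha_1\cdots\alpha_k)^2}=\Big(1-\frac{4c^2}{r^2}\Big)^{-L-1}\le Ce^{c^2\delta^2/6h},
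\]
so $\|v_h\|\le Ce^{c^2\delta^2/12h}$. The cutoffs in $t$ and in $x$ give
\[
\|Pv_h\|_m\le Ce^{c^2\delta^2/12h}\big(e^{-c^2\delta^2/6h}+e^{-r^2\im z/4h}\big).
\]
For small $c$, Lemma \ref{sub} applies uniformly in $t_0$. Its conclusion for the component $v_0$ shows that $G*\chi u$ is exponentially small near the origin. But $\int G\,dt\ge c'h^{1/2}$, and $G/\int G\,dt$ tends to the delta function. So $u=0$ near the origin, again a contradiction. \qed

\medskip
{\bf Proof of Theorem \ref{T2}:} For analytic media, (H) follows from (\ref{scal}) and Holmgren's theorem.

Embed $M$ in a closed real analytic manifold $M'$. Analytic media are dense among the smooth media on $M'$. We use a countable family of tests. A test consists of two rational balls $X'\Subset X$ in one of finitely many space-time charts, and a quadratic polynomial $\phi$ with rational coefficients. Put $X_2=X\cap\{\phi>0\}$ and $X_1=X_2\setminus\overline{X'}$. A medium passes the test if one of the following holds:

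(i) the covector $d\phi$ satisfies $|\tau|\ge\lambda_2$ somewhere in $\overline X$;

(ii) every solution in $L^2(X)$ that vanishes in $X_1$ vanishes in $X_2$.

Condition (i) is closed. Write (\ref{max}) as $\mathcal Mu=0$. Condition (ii) says that each member of a fixed countable dense subset of $L^2(X_2)$ lies in the closure of $\mathcal M^tC_0^\infty(X)+C_0^\infty(X_1)$. This is a $G_\delta$ condition on the medium. Analytic media pass every test, by Holmgren's theorem applied at a maximum of $\phi$ on the support. So the media that pass all tests form a residual set. They have the property (H), because a normal with $|\tau|<\lambda_2$ would produce a failed test.

The pairs of matrices that are not biaxial form a union of two submanifolds, of codimensions two and five. By Thom's transversality theorem, a residual set of media is biaxial outside a one-dimensional submanifold.

Finally, parametrize the metrics by their logarithms relative to a fixed metric. Restriction from $M'$ to $M$ then has a continuous linear right inverse. By the Kuratowski--Ulam theorem it takes residual sets to residual sets. \qed

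\section{The global step.}

Near $\Gamma$ use on each $M_j$ the semigeodesic coordinates $(x',s)$ of the metric of $\e_j$, with the same $x'$ on $\Gamma$. The next lemma holds for arbitrary media. For related results see [HT] and, for elasticity, [HNZ] and [ISSW].

\begin{lemma}\label{bdry}
If $\Lambda_1=\Lambda_2$ on $\Gamma\times(0,T_0)$, then $\e_1-\e_2$ and $\mu_1-\mu_2$ vanish to infinite order at $s=0$.
\end{lemma}

{\bf Proof:} Denote tangential components by a prime. Write the constitutive relations as
\[
\begin{aligned}
E_3&=eD_3-\alpha\cdot E',&\qquad D'&=\e'E'+\alpha D_3,\\
H_3&=mB_3-\beta\cdot H',&\qquad B'&=\mu'H'+\beta B_3 .
\end{aligned}
\]
The parameters $\pi=(e,\alpha,\e',m,\beta,\mu')$ determine the medium. In our coordinates $\alpha=0$ and $\det\e'=1$.

Freeze the coefficients at a point of $\Gamma$, and consider fields proportional to $e^{\kappa t+i\xi\cdot x'}$, $\kappa>0$. Let $J$ be the rotation by a right angle. Then (\ref{max}) becomes Berreman's system [Be]:
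\[
\begin{aligned}
\partial_sE'&=i\xi E_3+\kappa JB',&\qquad \kappa D_3&=iJ\xi\cdot H',\\
\partial_sH'&=i\xi H_3-\kappa JD',&\qquad \kappa B_3&=-iJ\xi\cdot E' .
\end{aligned}
\]
Thus $w=(E',H')$ satisfies $\partial_sw=\NN(\pi)w$, where $\NN$ is \emph{linear} in $\pi$. Put $[w,\tilde w]=JE'\cdot\overline{\tilde H'}$. For solutions,
\[
\partial_s[w,w]=-\kappa(\e E\cdot\bar E+\mu H\cdot\bar H).
\]
So $\NN$ has no imaginary eigenvalues. The form $[\cdot,\cdot]$ is Hermitian and positive on the stable subspace $V$ of $\NN$, and negative on the unstable one. Hence $V$ is two-dimensional and is a graph over $E'$.

It follows that for the variable coefficients there is a unique formal solution
\[
w\sim e^{(\kappa t+i\xi\cdot x')/h}\sum_{l\ge0}h^lw_l(x',s/h)
\]
with $w_l$ decaying exponentially in $s/h$ and with a prescribed compactly supported amplitude of $E'$ at $s=0$. Cut it off near $t=0$. By the energy estimate for the error and its time derivative, at $t=T_0/2$ the series is the asymptotic expansion of a true solution in $H(\operatorname{curl})$. Therefore $\Lambda$ determines all $w_l(x',0)$.

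Suppose that $\pi_1-\pi_2=s^k\dot\pi(x')+O(s^{k+1})$, $k\ge0$. We claim that
\begin{equation}\label{inv}
\NN(\dot\pi)V\subset V .
\end{equation}
For $k=0$ this holds because both media have the same $V$. For $k\ge1$ the terms $w_l$ with $l<k$ are the same for both media. The difference $w$ of the two terms $w_k$ decays and satisfies
\[
\partial_\sigma w=\NN w+\sigma^k\NN(\dot\pi)w_0,\qquad w(0)=0 .
\]
Let $\NN_-$ and $\NN_+$ be the maps induced by $\NN$ on $V$ and on $\C^4/V$, and let $Y:V\to\C^4/V$ be induced by $\NN(\dot\pi)$. Then
\[
\int_0^\infty\sigma^ke^{-\sigma\NN_+}Ye^{\sigma\NN_-}d\sigma=0 .
\]
The left side is $k!\,\mathcal S^{-k-1}Y$, where $\mathcal SY=\NN_+Y-Y\NN_-$ is invertible. So $Y=0$, which is (\ref{inv}).

By (\ref{inv}), $[\NN(\dot\pi)w,w]=\overline{[w,\NN(\dot\pi)w]}$ on $V$. That is,
\begin{equation}\label{form}
\dot\e'E'\cdot\bar E'-\dot e|D_3|^2=\dot\mu'H'\cdot\bar H'-\dot m|B_3|^2+2\re(\dot\beta\cdot H'\,\bar B_3).
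\end{equation}
Fix $\xi\ne0$ and let $\kappa\to0$. The decay rates are roots of $p$ and stay away from the imaginary axis. So the space of decaying fields $(E,H)$ tends to the span of the electrostatic and the magnetostatic solutions. For the first of these $H=0$, $E'=i\xi$, $D_3=-(\e'\xi\cdot\xi/e)^{1/2}$, and the second is similar. Hence (\ref{form}) gives
\[
\dot\e'=(\dot e/e)\e',\qquad \dot\mu'=(\dot m/m)\mu' .
\]
Since $\det\e'=1$ for both media, $\dot e=0$ and $\dot\e'=0$. Next take $\xi=0$, so that $B_3=0$. Then (\ref{form}) gives $\dot m=0$ and $\dot\mu'=0$.

Suppose that $\dot\beta\ne0$. Take $\xi\perp\dot\beta$, $\xi\ne0$, and the vector $w\in V$ with $E'=\xi$. It has $B_3=0$. Pairing it, in the polarized form of (\ref{form}), with a vector for which $B_3\ne0$, we get $\dot\beta\cdot H'=0$. So $H'$ is parallel to $E'$ and $[w,w]=0$, which is impossible. Thus $\dot\pi=0$, and the lemma follows by induction on $k$. \qed

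\medskip
{\bf Proof of Theorem \ref{T1}:} Extend the first medium across the boundary so that (H) holds. In case (a) we take a uniaxial extension and use Theorem \ref{T3}. Attach to both manifolds the set $W_0=\{-\chi(x')<s<0\}$, where $0\le\chi\in C_0^\infty(\Gamma)$ is small, with the coefficients of this extension. By Lemma \ref{bdry} both enlarged media are smooth. We keep the notation $M_j$ for them. Fix $T_1\in(T_*,T_0/2)$. We can choose $\chi$ so that $\mathrm{dist}(x,W_0)<T_1$ for all $x\in M_1$.

Let $\mathcal E$ be the space of pairs $d\alpha$ with $\alpha\in C_0^\infty(W_0)$. For $f\in\mathcal E$, replace $e^{tA_1}f$ in the original first manifold by the solution in the original second manifold with the same $E_{\tan}$. Since $\Lambda_1=\Lambda_2$, the result is $e^{tA_2}f$. Thus, using time reversal as well,
\[
(e^{tA_1}f,g)=(e^{tA_2}f,g)\quad\text{for }f,g\in\mathcal E,\ |t|<T_0 .
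\]
This is the Blagovestchenskii identity in our setting. It shows that the correspondence $e^{tA_1}f\mapsto e^{tA_2}f$, $|t|<T_0/2$, extends to a linear isometry.

The vectors $e^{tA_1}f$ with $|t|<T_1$ span a dense subspace of $\HH_1$. Indeed, if $v\in\HH_1$ is orthogonal to them, then $\partial_te^{tA_1}v=0$ in $W_0\times(-T_1,T_1)$. Mollify in $t$ and apply Lemma \ref{cont}. We get $v\in\ker A_1$, so $v=0$.

Hence the isometry is defined on $\HH_1$. It intertwines the groups for $|t|<T_0/2-T_1$, and therefore for all $t$. It also commutes with $R$. Its adjoint $U$ satisfies (\ref{U}). Since $U^*f=f$ for $f\in\mathcal E$, we have $A_1Uv=A_2v$ in $W_0$ for regular $v$. So $U$ acts as the identity in $W_0$ on the dense set of vectors $A_2v$. Thus $W_0\subset W$, and $\Phi$ is the identity on $W_0$.

Suppose that $y_k\in W$, $y_k\to z$ and $\Phi(y_k)\to z'$. We claim that $z$ is an interior point if and only if $z'$ is. Let $z$ be interior. Choose three regular $f^j\in\HH_1$ whose electric fields $E^j$ form a basis at $z$. The vectors $U^*f^j$ are regular, and their electric fields $\tilde E^j$ satisfy
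\begin{equation}\label{frame}
E^j=\Phi^*\tilde E^j\quad\text{in }W .
\end{equation}
Since $\Phi$ is an isometry for the metrics of $\e_j$, the $\tilde E^j$ form a basis at $z'$. Their tangential parts vanish on $\partial M_2$, so $z'$ is interior. The converse is proved in the same way, using $U$.

In the interior case, (\ref{frame}) expresses $d\Phi$ near $(z,z')$ as a smooth invertible function of $(y,\Phi(y))$. Hence the Lipschitz map $\Phi$ extends smoothly, as a local diffeomorphism, across the boundary of any small interior ball $\Omega\subset W$.

Let $\Sigma$ be empty in case (a). In case (b) let it be the closed set of points of the original $M_1$ that are not biaxial. Since $\Sigma$ has zero two-dimensional measure, almost every line in a coordinate chart misses it. In particular, $\operatorname{int}M_1\setminus\Sigma$ is connected. If $W$ did not contain this set, there would be a small ball $\Omega\subset W$ and a point $z\in\partial\Omega$ in $\operatorname{int}M_1\setminus(\Sigma\cup W)$. This contradicts Lemma \ref{local}.

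For the same reason $\Phi$ extends across $\Sigma$ as a Lipschitz map. By (\ref{frame}) the extension is a smooth local diffeomorphism, and (\ref{match}) holds for it. So $W=\operatorname{int}M_1$.

We have shown that $\Phi$ is an injective local isometry between the interiors, and by the claim above it is proper. So it is onto. It preserves the distance to the boundary and the normal geodesics, and hence extends to a diffeomorphism $M_1\to M_2$. Being the identity on $W_0$, it maps the original manifolds onto each other and fixes the part of $\Gamma$ where $\chi>0$.

This part can be made to contain any given point of $\Gamma$. Two isometries that agree on an open piece of the boundary coincide. Therefore $\Phi$ is the identity on all of $\Gamma$. \qed

\end{document}
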